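\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Tr}{\mathcal L}
\newcommand{\Cone}{\mathcal C}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Log}{Log}
\newcommand{\p}[1]{\bigskip\noindent\emph{#1.}}

\title[Monotonicity of Hausdorff dimension]{Monotonicity of Hausdorff dimension from the circle to the cauliflower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hausdorff dimension of the Julia set of $z^2+c$ is a strictly increasing and strictly convex function of $c\in[0,1/4]$, and that on each circle $|c|=r\le 1/4$ it is largest at $c=r$. We prove analogous statements for $z^d+c$. We also show that the hyperbolic dimension of $\lambda e^z$ is strictly increasing for $0<\lambda<1/e$.
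\end{abstract}

\maketitle

\section{Introduction}

Our main result is that the Hausdorff dimension of the Julia set of $z^2+c$ is strictly increasing on the interval $0\le c\le 1/4$. Along this interval the Julia set deforms from the unit circle to the curve known as the cauliflower. The same proof shows that the dimension is convex there, and it applies to $z^d+c$ in every degree. A companion argument treats the exponential family.

The monotonicity has been expected at least since the computations of Bodart--Zinsmeister \cite{BZ} and McMullen \cite{McM} in the 1990s. To our knowledge it has been proved only near the two ends of the interval, by Ruelle \cite{Ruelle} at the left end and by Havard--Zinsmeister \cite{HZ} at the right end. Both of those results come from asymptotic estimates. We use instead a positivity property that holds exactly on the whole interval.

\subsection{The quadratic family}

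Let $\delta(c)$ denote the Hausdorff dimension of the Julia set of $z^2+c$. The \emph{main cardioid} is the set of $c$ for which this polynomial has an attracting fixed point in $\C$. Its boundary is the curve $c=\mu(2-\mu)/4$ with $|\mu|=1$. Thus the main cardioid contains every point of the closed disk $|c|\le 1/4$ except $c=1/4$.

Ruelle \cite{Ruelle} proved that $\delta$ is real analytic on the main cardioid and that
\begin{equation}\label{eq:ruelle}
\delta(c)=1+\frac{|c|^2}{4\log 2}+O(|c|^3).
\end{equation}
Bodart--Zinsmeister \cite{BZ} proved that $\delta(c)\to\delta(1/4)$ as $c$ increases to $1/4$. The function is discontinuous from the right at $1/4$, by a theorem of Douady--Sentenac--Zinsmeister \cite{DSZ}.

\begin{theorem}\label{thm:quadratic}
Let $\delta(c)$ be the Hausdorff dimension of the Julia set of $z^2+c$.
\begin{enumerate}
\item On $[0,1/4]$ the function $\delta$ is strictly increasing and strictly convex.
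\item If $|c|\le 1/4$ then $\delta(c)\le\delta(|c|)$, with equality only when $c=|c|$.
\end{enumerate}
\end{theorem}

In particular, the cauliflower has strictly larger dimension than every other quadratic Julia set with $|c|\le 1/4$.

\subsection{Unicritical polynomials}

Theorem~\ref{thm:quadratic} follows from a quantitative statement that holds in all degrees. Fix an integer $d\ge 2$, and set
\[
f_c(z)=z^d+c \qquad\text{and}\qquad r_d=(d-1)\,d^{-d/(d-1)}.
\]
The number $r_d$ is the positive parameter at which $f_c$ has a parabolic fixed point, and $r_2=1/4$. From now on $J_c$ is the Julia set of $f_c$ and $\delta(c)$ is its Hausdorff dimension.

\begin{theorem}\label{thm:main}
Let $d\ge 2$.
\begin{enumerate}
\item For $0\le c<r_d$ we have
\[
\delta(c)\ge 1+\frac{c^2}{4\log d}
\qquad\text{and}\qquad
\delta'(c)\ge \frac{c}{4\log d}.
\]
\item On $[0,r_d)$ the function $1/\delta$ is strictly concave, and so $\delta$ is strictly convex.
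\item For complex $c$ with $|c|<r_d$ we have $\delta(c)\le\delta(|c|)$. Equality holds if and only if $c^{d-1}$ is a nonnegative real number.
\end{enumerate}
\end{theorem}

The first inequality says that the two leading terms of \eqref{eq:ruelle} are a lower bound all the way to the parabolic parameter. In the equality case of the third statement, $f_c$ is conjugate to $f_{|c|}$ by a rotation.

\subsection{Exponential maps}

The Julia set of $\lambda e^z$ has Hausdorff dimension 2 for every $\lambda\ne0$ \cite{McMarea}, and the interesting quantity is instead the \emph{hyperbolic dimension} $h(\lambda)$. For $0<|\lambda|<1/e$ this is the Hausdorff dimension of the set of points of the Julia set whose orbits do not tend to infinity. Urba\'nski--Zdunik \cite{UZ1,UZ2} proved that in this range $h$ is real analytic and takes values in $(1,2)$. Havard--Urba\'nski--Zinsmeister \cite{HUZ} studied its derivative near the parabolic parameter $1/e$, using a different normalization of the family.

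\begin{theorem}\label{thm:exp}
The function $h$ is strictly increasing on $(0,1/e)$. For complex $\lambda$ with $0<|\lambda|<1/e$ we have $h(\lambda)\le h(|\lambda|)$.
\end{theorem}

\p{The strategy} By Bowen's formula \cite{Bowen,Ruelle}, the number $\delta(c)$ is the zero of the pressure of $-t\log|f_c'|$. One cannot prove monotonicity by comparing these potentials orbit by orbit. For instance, as $c$ increases from $0$ to $1/4$, the multiplier of the repelling fixed point of $z^2+c$ falls from 2 to 1, while the multiplier of the cycle of period two rises from 4 to 5.

We compare Fourier coefficients instead. The Riemann map for the outside of $J_c$ is obtained from the identity by pulling back repeatedly through $f_c$. In logarithmic coordinates, this pullback preserves the power series with nonnegative coefficients. It follows that, as a function of the external angle, the potential is a constant plus a cosine series whose coefficients are nonnegative, increasing, and convex in $c$. The pressure is monotone in such coefficients. For exponential maps there is no such Riemann map, and we use a Laplace transform in place of the power series.

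\p{Comparison to earlier work} Havard--Zinsmeister \cite{HZ} proved that $\delta'(c)$ is comparable to $(1/4-c)^{\delta(1/4)-3/2}$ as $c$ increases to $1/4$. This is much finer information at the endpoint than our method gives. Ransford \cite{Ransford} proved that $1/\delta$ is superharmonic on the main cardioid. His theorem implies that the maximum of $\delta$ over the circle $|c|=r$ is a nondecreasing function of $r<1/4$, but it does not say where the maximum is attained. Expansions of the dimension in powers of $c$ appear in Ruelle \cite{Ruelle} and in Widom--Bensimon--Kadanoff--Shenker \cite{WBKS}. Rigorous numerical lower bounds are given by Dudko--Gorbovickis--Tucker \cite{DGT}.

The elementary inequalities of Section~\ref{sec:pressure} are classical in substance. Expanding an exponential and noting that every term is nonnegative is the standard proof of the first Griffiths inequality for ferromagnets \cite{Griffiths,Ginibre}. The same device was used by Makarov and Rohde to bound from below the integral means of maps defined by lacunary series; see \cite[Chapter~8]{Pommerenke}. Our contribution is to show that the maps $z^d+c$ and $\lambda e^z$ with positive parameter are ferromagnetic in this sense, with couplings that increase with the parameter.

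\p{Negative parameters} McMullen's computations also indicate that, in the quadratic family, $\delta$ is decreasing on the interval from the Feigenbaum parameter to $0$. See Jaksztas \cite{Jaksztas} for the behavior near $-3/4$. We do not prove this companion statement. For $c<0$ the Fourier coefficients have both signs, and our method gives only the upper bound in Theorem~\ref{thm:quadratic}(2).

\subsection{Overview of the paper}

The proof for polynomials has two independent ingredients. In Section~\ref{sec:pullback} we prove Proposition~\ref{prop:positive}, the positivity statement for the Riemann map. In Section~\ref{sec:pressure} we prove Proposition~\ref{prop:pressure}, which collects three inequalities for the pressure of a cosine series and makes no reference to Julia sets. Section~\ref{sec:polynomial} combines the two to prove Theorems~\ref{thm:main} and~\ref{thm:quadratic}. In Section~\ref{sec:exp} we prove Proposition~\ref{prop:laplace}, the positivity statement for exponential maps, and deduce Theorem~\ref{thm:exp}.

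\section{Pullback preserves positivity}
\label{sec:pullback}

In this section we prove Proposition~\ref{prop:positive}, which describes how the Riemann map for the outside of $J_c$ depends on $c$. We first recall the standard facts about this map; see \cite[Chapters~II, III, and~VI]{CG}.

\p{The B\"ottcher parameterization} Let $x_0=d^{-1/(d-1)}$. We have
\[
x_0^d+r_d=x_0 \qquad\text{and}\qquad r_d/x_0=1-1/d.
\]
Suppose that $|c|<r_d$. Then $f_c$ maps the closed disk $|z|\le x_0$ into its interior. So $f_c$ has an attracting fixed point, which attracts the only finite critical point. It follows that $f_c$ is hyperbolic and that $J_c$ is a Jordan curve.

There is a unique germ $\phi_c$ at infinity with $\phi_c(w)/w\to1$ and
\begin{equation}\label{eq:bottcher}
f_c(\phi_c(w))=\phi_c(w^d).
\end{equation}
It extends to a conformal map from $\{|w|>1\}$ onto the outside of $J_c$, and then to a homeomorphism of the closures. In particular $\phi_c$ conjugates $w\mapsto w^d$ on the unit circle to $f_c$ on $J_c$.

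\begin{proposition}\label{prop:positive}
There are real numbers $a_{k,n}\ge0$, defined for $k,n\ge1$, with the following properties.
\begin{enumerate}
\item We have $\sum_{k,n}a_{k,n}r_d^k\le(\log d)/(d-1)$.
\item If $|c|<r_d$ and $|w|\ge1$, then
\[
\phi_c(w)=w\,e^{-L(c,1/w)},\qquad\text{where}\qquad L(c,\zeta)=\sum_{k,n\ge1}a_{k,n}\,c^k\zeta^n.
\]
\item For all $k,j\ge1$ we have $a_{k,kd^j}\ge 1/(kd^j)$.
\end{enumerate}
\end{proposition}

\p{The pullback operator} Equation \eqref{eq:bottcher} says that $\phi_c$ is fixed by the operation that replaces $\phi(w)$ with $(\phi(w^d)-c)^{1/d}$. If we write $\phi(w)=we^{-M(c,1/w)}$, this operation replaces $M$ with
\begin{equation}\label{eq:sigma}
\sigma(M)(c,\zeta)=\frac1d\,M(c,\zeta^d)+\frac1d\sum_{m\ge1}\frac1m\Bigl(c\,\zeta^d\,e^{M(c,\zeta^d)}\Bigr)^m .
\end{equation}
The point is that no minus sign appears in \eqref{eq:sigma}.

Let $\Cone$ be the set of formal power series in $c$ and $\zeta$ that are divisible by $c\zeta$ and have nonnegative coefficients. We order $\Cone$ coefficientwise. Formula \eqref{eq:sigma} defines an order-preserving map $\sigma\colon\Cone\to\Cone$. For $M\in\Cone$ we write
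\[
\|M\|=M(r_d,1)\in[0,\infty].
\]

\begin{proof}[Proof of Proposition~\ref{prop:positive}]
Let $B=-\log x_0=(\log d)/(d-1)$. We first claim that $\|M\|\le B$ implies $\|\sigma(M)\|\le B$. Indeed, we have $r_de^{\|M\|}\le r_d/x_0<1$, so the series in \eqref{eq:sigma} converges at $(r_d,1)$. All terms are nonnegative, so we may sum them in any order. This gives
\[
e^{-d\|\sigma(M)\|}=e^{-\|M\|}\bigl(1-r_de^{\|M\|}\bigr)=e^{-\|M\|}-r_d\ge x_0-r_d=x_0^d,
\]
which proves the claim.

Let $L_0=0$ and $L_{N+1}=\sigma(L_N)$. Since $L_0\le L_1$ and $\sigma$ preserves order, the sequence $L_N$ is increasing. By the claim, $\|L_N\|\le B$ for all $N$. Hence $L_N$ converges coefficientwise to some $L\in\Cone$ with $\|L\|\le B$, and $\|L-L_N\|\to0$ by monotone convergence. Let $a_{k,n}$ be the coefficients of $L$. The first statement now holds.

We turn to the second statement. On the closed bidisk $|c|\le r_d$, $|\zeta|\le1$, the functions $L_N$ converge uniformly to $L$, and the expression in parentheses in \eqref{eq:sigma} has modulus at most $1-1/d$ for each $M=L_N$. We may therefore pass to the limit and obtain $L=\sigma(L)$. Exponentiating gives
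\[
e^{-dL(c,\zeta)}=e^{-L(c,\zeta^d)}-c\,\zeta^d .
\]
If we put $\zeta=1/w$ and multiply by $w^d$, we find that $we^{-L(c,1/w)}$ satisfies \eqref{eq:bottcher}. Its ratio to $w$ tends to 1 at infinity. It therefore equals $\phi_c$ near infinity, hence for $|w|>1$, and hence by continuity for $|w|\ge1$.

For the third statement, we use $L=\sigma(L)$ and keep only the constant term of each exponential in \eqref{eq:sigma}. This gives the coefficientwise inequality
\[
L(c,\zeta)\ \ge\ \frac1d\,L(c,\zeta^d)+\frac1d\sum_{k\ge1}\frac{c^k\zeta^{kd}}{k}.
\]
Thus $a_{k,kd}\ge1/(kd)$ and $a_{k,dn}\ge a_{k,n}/d$. The statement follows by induction on $j$.
\end{proof}

\section{Pressure of positive potentials}
\label{sec:pressure}

The purpose of this section is to prove Proposition~\ref{prop:pressure}, which converts inequalities between Fourier coefficients into inequalities between pressures.

\p{Normalized pressure} Let $\T=\R/2\pi\Z$, and let $T\colon\T\to\T$ be multiplication by $d$. Integrals over $\T$ are taken with respect to Lebesgue probability measure. For a continuous function $\psi\colon\T\to\R$ we write
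\[
S_N\psi=\psi+\psi\circ T+\dots+\psi\circ T^{N-1},
\]
and we define $p(\psi)$ to be the topological pressure of $\psi$ minus $\log d$; see \cite{PU} for background on pressure. We have
\begin{equation}\label{eq:p}
p(\psi)=\lim_{N\to\infty}\frac1N\log\int_\T e^{S_N\psi}.
\end{equation}
Indeed, $T^{-N}(0)$ cuts $\T$ into $d^N$ arcs of equal length, the topological pressure is the exponential growth rate of the sum over these arcs of $\sup e^{S_N\psi}$, and the oscillation of $S_N\psi$ on each arc is $o(N)$ by uniform continuity.

We will use three consequences of \eqref{eq:p}. First, $p$ is convex, by H\"older's inequality. Second, $p$ is 1-Lipschitz for the sup norm. Third, $p(\psi)=p(\chi)$ whenever $S_N\psi-S_N\chi$ is bounded independently of $N$.

\p{Positive potentials and domination} By a \emph{positive potential} we mean a function of the form
\[
\psi(\theta)=\sum_{n\ge1}b_n\cos n\theta,\qquad b_n\ge0,\qquad\sum_n b_n<\infty .
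\]
The adjective refers to the coefficients; the function itself has mean zero. We say that this $\psi$ \emph{dominates} a function $\chi$ if
\[
\chi(\theta)=\re\sum_{n\ge1}\alpha_ne^{in\theta}
\]
for some complex numbers $\alpha_n$ with $|\alpha_n|\le b_n$.

\begin{proposition}\label{prop:pressure}
Let $\psi$ be a positive potential.
\begin{enumerate}
\item If $\psi$ dominates $\chi$, then $p(\chi)\le p(\psi)$.
\item If $\chi$ is a positive potential, then $p(\psi+\chi)\ge p(\psi)+p(\chi)$.
\item We have $p(\psi)\ge\log\int_\T e^\psi$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work in the Banach algebra of absolutely convergent Fourier series. Write $F\prec G$ if $|\hat F(n)|\le\hat G(n)$ for all $n\in\Z$. This relation is preserved by sums, products, multiplication by positive constants, composition with $T$, and limits in the algebra. It is therefore preserved by $S_N$ and by the exponential.

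If $\psi$ dominates $\chi$ then $\chi\prec\psi$, and so $e^{S_N\chi}\prec e^{S_N\psi}$. Comparing the coefficients at $n=0$ and applying \eqref{eq:p} gives the first statement.

Now suppose that $F$ and $G$ have nonnegative Fourier coefficients. Then so does $FG$, and
\begin{equation}\label{eq:product}
\int_\T FG=\sum_{n\in\Z}\hat F(n)\hat G(-n)\ \ge\ \hat F(0)\hat G(0)=\int_\T F\int_\T G .
\end{equation}
Taking $F=e^{S_N\psi}$ and $G=e^{S_N\chi}$ gives the second statement.

Finally, $e^{S_N\psi}$ is a product of the $N$ functions $e^{\psi\circ T^j}$. Each of them has nonnegative Fourier coefficients and has the same integral as $e^\psi$. Repeated use of \eqref{eq:product} gives $\int_\T e^{S_N\psi}\ge(\int_\T e^\psi)^N$, and the third statement follows.
\end{proof}

\section{Proof of monotonicity: Polynomials}
\label{sec:polynomial}

We now combine Propositions~\ref{prop:positive} and~\ref{prop:pressure} to prove Theorem~\ref{thm:main}, and then we derive Theorem~\ref{thm:quadratic}. The link between the two propositions is Bowen's formula.

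\p{The potential} For $|c|<r_d$ let
\[
\psi_c(\theta)=(d-1)\re L(c,e^{i\theta})=\re\sum_{n\ge1}\alpha_n(c)e^{in\theta},
\qquad\text{where}\quad
\alpha_n(c)=(d-1)\sum_{k\ge1}a_{k,n}c^k .
\]
By Proposition~\ref{prop:positive}(1) we have $|\psi_c|\le\log d$, and $\psi_c$ is a positive potential when $c\ge0$. The homeomorphism $\theta\mapsto\phi_c(e^{-i\theta})$ conjugates $T$ to $f_c|J_c$. By Proposition~\ref{prop:positive}(2), it carries the function $\log|f_c'(z)|=\log d+(d-1)\log|z|$ to the function $\log d-\psi_c(\theta)$.

\p{Bowen's formula} It follows that the topological pressure of $-t\log|f_c'|$ on $J_c$ is
\[
P(t,c)=p(t\psi_c)-(t-1)\log d .
\]
We use the following theorem of Bowen \cite{Bowen} and Ruelle \cite{Ruelle}, which applies because $f_c$ is hyperbolic: \emph{the function $t\mapsto P(t,c)$ is strictly decreasing, its unique zero is $\delta(c)$, and $\delta$ is real analytic on the disk $|c|<r_d$.} Since $J_c$ is a Jordan curve, we have $1\le\delta(c)\le2$. Also $\delta(0)=1$.

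\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are four steps. We prove the lower bound on $\delta$, then the concavity of $1/\delta$, then the derivative bound and strict concavity, and finally the comparison between $c$ and $|c|$.

\p{Step 1: The lower bound} Let $0\le c<r_d$. Consider the positive potentials
\[
\chi(\theta)=\sum_{k\ge1}\frac{c^k}{k}\cos k\theta=-\log|1-ce^{i\theta}|
\qquad\text{and}\qquad
\tilde\chi=(d-1)\sum_{j\ge1}d^{-j}\,\chi\circ T^j .
\]
By Proposition~\ref{prop:positive}(3), the potential $\psi_c$ dominates $\tilde\chi$. The weights $(d-1)d^{-j}$ sum to 1, and $|S_N(\chi\circ T^j)-S_N\chi|\le2j\sup|\chi|$. Hence $S_N\tilde\chi-S_N\chi$ is bounded independently of $N$.

Let $0<t\le2$ and $s=t/2$. We have
\[
p(t\psi_c)\ \ge\ p(t\tilde\chi)\ =\ p(t\chi)\ \ge\ \log\int_\T|1-ce^{i\theta}|^{-2s}
\ =\ \log\sum_{k\ge0}\left(\frac{s(s+1)\cdots(s+k-1)}{k!}\right)^{2}c^{2k}.
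\]
The four steps use Proposition~\ref{prop:pressure}(1), the previous paragraph, Proposition~\ref{prop:pressure}(3), and Parseval's identity for the binomial series of $(1-ce^{i\theta})^{-s}$.

Since $s\le1$, we have $s+j\ge s(j+1)$ for all $j\ge0$. So the last sum is at least $\sum_k(sc)^{2k}$, which is at least $e^{s^2c^2}$. Thus $p(t\psi_c)\ge t^2c^2/4$. Taking $t=\delta(c)$ gives
\[
(\delta(c)-1)\log d=p(\delta(c)\psi_c)\ge\frac{\delta(c)^2c^2}{4}\ge\frac{c^2}{4}.
\]
This is the first inequality of the theorem.

\p{Step 2: Concavity} Let $c_0,c_1\in[0,r_d)$, and let $s_0,s_1\ge0$ with $s_0+s_1=1$. Set
\[
c=s_0c_0+s_1c_1,\qquad u_i=1/\delta(c_i),\qquad u=s_0u_0+s_1u_1 .
\]
Each $\alpha_n$ is a power series with nonnegative coefficients, so it is nonnegative and convex on $[0,r_d)$. Therefore $s_0\psi_{c_0}+s_1\psi_{c_1}$ dominates $\psi_c$. We obtain
\begin{align*}
p\Bigl(\frac{\psi_c}{u}\Bigr)
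&\le p\Bigl(\frac{s_0u_0}{u}\cdot\frac{\psi_{c_0}}{u_0}+\frac{s_1u_1}{u}\cdot\frac{\psi_{c_1}}{u_1}\Bigr)\\
&\le \frac{s_0u_0}{u}\,p\Bigl(\frac{\psi_{c_0}}{u_0}\Bigr)+\frac{s_1u_1}{u}\,p\Bigl(\frac{\psi_{c_1}}{u_1}\Bigr)\\
&=\frac{s_0(1-u_0)+s_1(1-u_1)}{u}\,\log d
\ =\ \Bigl(\frac1u-1\Bigr)\log d .
\end{align*}
The first line is Proposition~\ref{prop:pressure}(1), the second is the convexity of $p$, and the third is Bowen's formula at $c_0$ and $c_1$. The result says that $P(1/u,c)\le0$. Hence $\delta(c)\le1/u$, that is, $1/\delta(c)\ge u$. So $1/\delta$ is concave on $[0,r_d)$.

\p{Step 3: The derivative and strict concavity} Let $g=1/\delta$, and let $0<c<r_d$. Since $g$ is concave and $g(0)=1$, we have $g'(c)\le(g(c)-1)/c$. Rewriting this in terms of $\delta$ and applying Step~1, we find
\[
\delta'(c)\ \ge\ \frac{\delta(c)(\delta(c)-1)}{c}\ \ge\ \frac{c}{4\log d}.
\]
We also have $\delta'(0)=0$, since $\delta$ has a minimum at $0$. This completes the proof of the first statement.

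Suppose that $g$ is not strictly concave on $[0,r_d)$. Then it is affine on some subinterval, and by analyticity it is affine on $(-r_d,r_d)$. It has a maximum at $0$, so it is constant, contrary to Step~1. Thus $g$ is strictly concave. Since $x\mapsto1/x$ is convex and strictly decreasing for $x>0$, the function $\delta$ is strictly convex. This proves the second statement.

\p{Step 4: Complex parameters} Let $r=|c|<r_d$. The triangle inequality gives $|\alpha_n(c)|\le\alpha_n(r)$ for all $n$. We can do better when $n=d^2$. By Proposition~\ref{prop:positive}(3), both $a_{1,d^2}$ and $a_{d,d^2}$ are at least $d^{-2}$. So $\alpha_{d^2}(c)$ is the sum of $(d-1)d^{-2}(c+c^d)$ and a power series in $c$ with nonnegative coefficients. It follows that
\[
|\alpha_{d^2}(c)|\le\alpha_{d^2}(r)-\eta,
\qquad\text{where}\quad
\eta=\eta(c)=\frac{d-1}{d^2}\bigl(r+r^d-|c+c^d|\bigr)\ge0 .
\]
Let $\omega(\theta)=\eta\cos(d^2\theta)$. Then $\psi_r-\omega$ is a positive potential, and it dominates $\psi_c$. For $t\ge1$, the three parts of Proposition~\ref{prop:pressure} give
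\[
p(t\psi_r)\ \ge\ p(t(\psi_r-\omega))+p(t\omega)\ \ge\ p(t\psi_c)+\log\int_\T e^{t\omega}\ \ge\ p(t\psi_c)+\log\Bigl(1+\frac{\eta^2}{4}\Bigr).
\]
For the last inequality, expand the exponential and note that the odd powers of $\omega$ have integral zero.

Taking $t=\delta(c)$, we obtain $P(\delta(c),r)\ge\log(1+\eta^2/4)\ge0$, and hence $\delta(c)\le\delta(r)$. Because $|\psi_r|\le\log d$, the function $t\mapsto P(t,r)$ is Lipschitz with constant $2\log d$. It vanishes at $\delta(r)$, and so
\begin{equation}\label{eq:gap}
\delta(|c|)-\delta(c)\ \ge\ \frac{\log(1+\eta(c)^2/4)}{2\log d}.
\end{equation}
If $c^{d-1}$ is not a nonnegative real number, then $\eta(c)>0$ and so $\delta(c)<\delta(|c|)$. Otherwise $c=\xi r$ with $\xi^{d-1}=1$. In that case $f_c(\xi z)=\xi f_r(z)$, so $J_c=\xi J_r$ and the dimensions are equal. This proves the third statement.
\end{proof}

It remains to extend these conclusions to the closed disk when $d=2$.

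\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
By Theorem~\ref{thm:main}, the function $\delta$ is strictly increasing and strictly convex on $[0,1/4)$. By the theorem of Bodart--Zinsmeister, its restriction to $[0,1/4]$ is continuous. The first statement follows.

For the second statement, the only case not covered by Theorem~\ref{thm:main} is $|c|=1/4$ with $c\ne1/4$. Such a $c$ lies in the main cardioid, so $\delta$ is continuous at $c$. Apply \eqref{eq:gap} to the parameter $sc$ and let $s$ increase to 1. We find that \eqref{eq:gap} holds for $c$ itself. Since $\eta(c)>0$, we conclude that $\delta(c)<\delta(1/4)$.
\end{proof}

\section{Proof of monotonicity: Exponential maps}
\label{sec:exp}

In this section we prove Theorem~\ref{thm:exp}. The role of Proposition~\ref{prop:positive} is played by Proposition~\ref{prop:laplace}, which expresses the iterates of the transfer operator as superpositions, with positive weights, of monomials in $\lambda$ and $\bar\lambda$ with real exponents.

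\p{The transfer operator} Let $0<|\lambda|<1/e$, and let $H$ be the half-plane $\re z>1$. The map $\lambda e^z$ sends the complement of $H$ into a compact subset of the unit disk. So the complement of $H$ lies in the basin of an attracting fixed point, and the Julia set lies in $H$.

Choose a logarithm $\ell$ of $\lambda$, and write $\Log$ for the principal logarithm. For $k\in\Z$ the map
\[
g_k(z)=\Log(z+2\pi ik)-\ell
\]
is univalent on $H$ and satisfies $\re g_k(z)>\log(1/|\lambda|)>1$. These maps represent the inverse branches of the map that $\lambda e^z$ induces on the cylinder $\C/2\pi i\Z$. For $t>1$ and a bounded $2\pi i$-periodic function $F$ on $H$, let
\[
(\Tr_{t,\lambda}F)(z)=\sum_{k\in\Z}|z+2\pi ik|^{-t}F(g_k(z)).
\]
This is again bounded and periodic. Indeed, comparison with an integral gives a constant $C_t$ with
\begin{equation}\label{eq:sum}
\sum_{k\in\Z}|z+2\pi ik|^{-t}\le C_t\,(\re z)^{1-t}\qquad\text{for all }z\in H.
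\end{equation}

The pressure is
\[
Q(t,\lambda)=\limsup_{N\to\infty}\frac1N\log(\Tr_{t,\lambda}^N1)(z).
\]
The number $(\Tr_{t,\lambda}^N1)(z)$ is the sum of $|g'(z)|^t$ over all compositions $g$ of $N$ of the maps $g_k$. So by the Koebe distortion theorem, $Q$ does not depend on $z\in H$. We use the version of Bowen's formula proved by Urba\'nski--Zdunik \cite{UZ1,UZ2}: \emph{the function $t\mapsto Q(t,\lambda)$ is finite and strictly decreasing on $(1,\infty)$, and its unique zero is $h(\lambda)$.}

\p{Periodic exponentials} Let
\[
\Sigma=\{(u,v)\in[0,\infty)^2 : v-u\in\Z\}.
\]
This set is closed under addition. It is a union of rays, and we give it the measure $d\tau$ that equals $du$ on each ray. For $\tau=(u,v)\in\Sigma$ we set
\[
|\tau|=u+v,\qquad e_\tau(z)=e^{-uz-v\bar z},\qquad \lambda^\tau=e_\tau(-\ell).
\]
The function $e_\tau$ is $2\pi i$-periodic, so $\lambda^\tau$ does not depend on the choice of $\ell$. We have $|e_\tau(z)|=e_\tau(\re z)$ and $|\lambda^\tau|=|\lambda|^{|\tau|}$. If $\lambda>0$ then $\lambda^\tau=\lambda^{|\tau|}$.

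\begin{proposition}\label{prop:laplace}
Let $t>1$ and $N\ge0$. There is a positive measure $m_N$ on $\Sigma\times\Sigma$, independent of $\lambda$, so that
\[
(\Tr_{t,\lambda}^N1)(z)=\int\lambda^\rho\,e_\tau(z)\,dm_N(\rho,\tau)
\]
for all $z\in H$ and $0<|\lambda|<1/e$. The integral converges absolutely.
\end{proposition}

The inductive step in the proof rests on the following instance of Poisson summation. For $a>0$, let $\kappa_a(s)=s^{a-1}/\Gamma(a)$ when $s>0$, and let $\kappa_a(s)=0$ when $s\le0$. For $\tau=(u,v)$ and $\tau'=(u',v')$ in $\Sigma$ we define
\[
K(\tau,\tau')=\kappa_{u+t/2}(u')\,\kappa_{v+t/2}(v')\ \ge\ 0 .
\]

\begin{lemma}\label{lem:poisson}
Let $t>1$, $\tau\in\Sigma$, and $z\in H$. Then
\[
\sum_{k\in\Z}|z+2\pi ik|^{-t}\,e_\tau\bigl(\Log(z+2\pi ik)\bigr)=\int_\Sigma K(\tau,\tau')\,e_{\tau'}(z)\,d\tau' ,
\]
and the integral converges absolutely.
\end{lemma}

\begin{proof}
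Write $\tau=(u,v)$ and $z=x+iy$, and let $a=u+t/2$ and $b=v+t/2$. For $w\in H$ we have $|w|^{-t}e_\tau(\Log w)=w^{-a}\bar w^{-b}$. So for fixed $x$ the left side of the lemma is the $2\pi$-periodization in $y$ of $(x+iy)^{-a}(x-iy)^{-b}$. Since $a+b>1$, this periodization is continuously differentiable. It is therefore the sum of its Fourier series, which converges absolutely. Its $n$th Fourier coefficient is
\[
\gamma_n=\frac1{2\pi}\int_\R(x+iy)^{-a}\,\overline{(x+iy)^{-b}}\,e^{-iny}\,dy .
\]

We have
\[
(x+iy)^{-a}=\int_\R\kappa_a(s)e^{-sx}e^{-isy}\,ds,
\]
and similarly for $b$. The functions $\kappa_a(s)e^{-sx}$ and $\kappa_b(s)e^{-sx}$ are square integrable, because $a$ and $b$ exceed $1/2$. Plancherel's theorem now gives
\[
\gamma_n=\int_\R\kappa_a(s)\,\kappa_b(s+n)\,e^{-(2s+n)x}\,ds .
\]
If $\tau'=(s,s+n)$ then $e_{\tau'}(z)=e^{-(2s+n)x}e^{iny}$. Thus $\gamma_ne^{iny}$ is the integral of $K(\tau,\tau')e_{\tau'}(z)$ over the ray $v'-u'=n$, and $\gamma_n$ is the integral of the absolute value. Summing over $n$ proves the lemma.
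\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:laplace}]
We use induction on $N$. For $N=0$ we take the unit mass at the origin of $\Sigma\times\Sigma$.

Suppose that we have constructed $m_N$. Since $e_\tau(g_k(z))=\lambda^\tau e_\tau(\Log(z+2\pi ik))$, we have
\[
(\Tr_{t,\lambda}^{N+1}1)(z)=\sum_{k\in\Z}\int\lambda^{\rho+\tau}\,|z+2\pi ik|^{-t}\,e_\tau\bigl(\Log(z+2\pi ik)\bigr)\,dm_N(\rho,\tau).
\]
We claim that the sum and the integral can be exchanged. We have $|e_\tau(\Log w)|\le1$ for $w\in H$. Also, the inductive hypothesis at the parameter $|\lambda|$ and the point $\log(1/|\lambda|)\in H$ shows that $\int|\lambda^{\rho+\tau}|\,dm_N$ is finite. The claim follows from \eqref{eq:sum} and Fubini's theorem.

By Lemma~\ref{lem:poisson} we now have
\begin{equation}\label{eq:step}
(\Tr_{t,\lambda}^{N+1}1)(z)=\int\!\!\int_\Sigma\lambda^{\rho+\tau}\,e_{\tau'}(z)\,K(\tau,\tau')\,d\tau'\,dm_N(\rho,\tau).
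\end{equation}
Replacing $\lambda$ with $|\lambda|$ and $z$ with $\re z$ replaces the integrand with its absolute value, and the left side remains finite. So the double integral converges absolutely. We may therefore take $m_{N+1}$ to be the image of the positive measure $K(\tau,\tau')\,d\tau'\,dm_N(\rho,\tau)$ under the map $(\rho,\tau,\tau')\mapsto(\rho+\tau,\tau')$. Then \eqref{eq:step} is the desired formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Fix $t>1$. We compute $Q$ at the point $z=2$, where every $e_\tau$ is positive. By Proposition~\ref{prop:laplace} and the triangle inequality,
\[
(\Tr_{t,\lambda}^N1)(2)\ \le\ \int|\lambda|^{|\rho|}e^{-2|\tau|}\,dm_N(\rho,\tau)\ =\ (\Tr_{t,|\lambda|}^N1)(2).
\]
Hence $Q(t,\lambda)\le Q(t,|\lambda|)$. Taking $t=h(\lambda)$ gives $Q(h(\lambda),|\lambda|)\ge0$, and so $h(\lambda)\le h(|\lambda|)$. This is the second statement.

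For the first statement, let $q(a)=Q(t,e^a)$ for $a<-1$. We claim that $q$ is strictly increasing. By Proposition~\ref{prop:laplace} we have
\[
\log(\Tr_{t,e^a}^N1)(2)=\log\int e^{a|\rho|}e^{-2|\tau|}\,dm_N(\rho,\tau).
\]
The right side is nondecreasing in $a$, and it is convex in $a$ by H\"older's inequality. So $q$ is nondecreasing and convex. Next, when $\lambda=e^a$ the image of each $g_k$ lies in the half-plane $\re z>|a|$. Thus \eqref{eq:sum} gives
\[
q(a)\le\log C_t+(1-t)\log|a| ,
\]
and $q(a)\to-\infty$ as $a\to-\infty$. A nondecreasing convex function that is constant on an interval is constant everywhere to the left of that interval. Since $q$ is finite and tends to $-\infty$, this cannot happen for $q$. The claim follows.

Finally, let $0<\lambda_0<\lambda_1<1/e$, and apply the claim with $t=h(\lambda_0)$. We obtain
\[
Q(h(\lambda_0),\lambda_1)>Q(h(\lambda_0),\lambda_0)=0 .
\]
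Since $Q$ is decreasing in $t$, we conclude that $h(\lambda_1)>h(\lambda_0)$.
\end{proof}

\end{document}
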